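\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sgc}{\operatorname{sgc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\mat}[1]{\begin{bmatrix}#1\end{bmatrix}}

\begin{document}

\title[Polynomial isomorphisms and shift equivalence]{Polynomial isomorphisms of Cuntz--Krieger algebras and shift equivalence}
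\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every isomorphism between the dimension triples of two finite essential matrices is induced by a gauge-equivariant stable isomorphism of Cuntz--Krieger algebras that sends generators to polynomials in the generators. Thus two matrices are shift equivalent exactly when one Leavitt path algebra has a dense graded embedding in a full corner of the other, and exactly when a single finite unitary matrix induces a strong Morita equivalence of their Pimsner dilations.

The proof constructs polynomial automorphisms that violate sign-gyration compatibility, and combines them with a recent realization theorem for conjugacies of mixing shifts of finite type.
\end{abstract}

\maketitle

\section{Introduction}

A finite directed graph gives rise to a shift of finite type, to a Leavitt path algebra, and to the Cuntz--Krieger algebra that completes it. The classification of all three is governed by two relations of Williams.

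\begin{Def}[\cite{Wil73}]
Square matrices $A$ and $B$ over $\bN$ are \emph{shift equivalent} (SE) if there are matrices $R,S$ over $\bN$ and a lag $m\geq1$ with
\[
AR=RB,\quad SA=BS,\quad RS=A^m,\quad SR=B^m .
\]
\emph{Strong shift equivalence} (SSE) is the equivalence relation generated by the case $m=1$.
\end{Def}

SSE is conjugacy of the shifts, and it is strictly finer than SE \cite{KR99}. If the Cuntz--Krieger algebras $\cO_A$ and $\cO_B$ are gauge-equivariantly stably isomorphic, then $A$ and $B$ are SE. Carlsen, Dor-On and Eilers \cite{CDE} call this \emph{Krieger's corollary}, and its converse is one of their motivating problems. Bratteli and Kishimoto \cite{BK00} proved the converse for primitive matrices by a Rokhlin argument, which gives no formula for the isomorphism. For general essential matrices, Bilich, Dor-On and Ruiz \cite{BDR} obtained an equivariant homotopy equivalence.

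Attempts to build the isomorphism from finite data have led back to SSE. Kakariadis and Katsoulis \cite{KK14} proposed to turn the C*-correspondence $X(R)$ into a strong Morita equivalence of the Pimsner dilations $X(A)_\infty$ and $X(B)_\infty$. It is shown in \cite{CDE} that doing so with path isomorphisms forces SSE. Hazrat \cite{Haz13} conjectured that the dimension triple classifies the Leavitt path algebra $L_A$ as a graded algebra. Maps of dimension triples do lift to graded homomorphisms \cite{Arn23,Vas23}, but Bilich and Dor-On \cite{BD26} proved that graded Morita equivalence of Leavitt path algebras is again SSE.

Our main result is that finite data suffice nonetheless. The graded homomorphism can always be chosen with dense range.

\begin{Thm}\label{t:lift}
Let $A$ and $B$ be finite square matrices over $\bN$ with no zero rows, and let $h$ be an isomorphism of their dimension triples. Then $h$ is induced by a graded $*$-homomorphism
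\[
\varphi:L_A\to pM_k(L_B)p
\]
which extends to an isomorphism $\cO_A\cong pM_k(\cO_B)p$. Here $p$ is a full projection in the degree zero part of $M_k(L_B)$. If $h[1]=[1]$, one can take $k=1$ and $p=1$.
\end{Thm}

We write $\F_A$ for the fixed point algebra of the gauge action on $\cO_A$.

\begin{Thm}\label{t:main}
For finite essential matrices $A$ and $B$ over $\bN$, the following are equivalent.
\begin{enumerate}
\item $A$ and $B$ are shift equivalent.
\item There are a matrix $R$ over $\bN$ and a unitary isomorphism
\[
U:X(A)\otimes X(R)\to X(R)\otimes X(B)
\]
such that the induced left action of $\F_A$ makes $X(R)\otimes\F_B$ a strong Morita equivalence between $X(A)_\infty$ and $X(B)_\infty$.
\item $L_A$ is graded $*$-isomorphic to a dense subalgebra of $pM_k(L_B)p$, for a full projection $p$ in the degree zero part of some $M_k(L_B)$.
\item $\cO_A$ and $\cO_B$ are equivariantly stably isomorphic.
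\end{enumerate}
\end{Thm}

The implications from (1) to (2) and (3) are new already for primitive matrices. They contain the converse to Krieger's corollary, and their proof uses no Rokhlin property or approximate intertwining; compare the closing remark of \cite{CDE}. If in (2) we ask for a path isomorphism, or in (3) for a surjection, the condition becomes SSE. This gives the following cutoff.

\begin{Thm}\label{t:cutoff}
There are primitive matrices $A$ and $B$ such that each of $L_A$ and $L_B$ is graded $*$-isomorphic to a dense unital subalgebra of the other, although $L_A$ and $L_B$ are not graded isomorphic.
\end{Thm}

The obstruction to SSE comes from the sign-gyration compatibility condition \cite{KRW92}. For example, if a graph has just one short cycle, an automorphism of the shift that acts trivially on the dimension group cannot rotate that cycle. We show that a polynomial automorphism of the C*-algebra can. This lets us prescribe any finite list of sign-gyration numbers. That these numbers are the only obstruction for primitive matrices is a theorem from the recent preprint \cite{Dec}. We quote it as Theorem \ref{t:realization} and use it once, in Corollary \ref{c:primitive}. The three theorems above depend on it, while the constructions before that corollary do not.

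Section \ref{s:prelim} fixes notation. Section \ref{s:poly} introduces polynomial isomorphisms and shows that they extend from subgraphs. In Section \ref{s:cycle} we rotate a cycle, and in Section \ref{s:sgc} we settle the primitive case. Section \ref{s:final} treats general matrices and proves the theorems above.

\section{Preliminaries}\label{s:prelim}

We refer to \cite{LM95} for symbolic dynamics and to \cite{CDE} for the correspondences $X(R)$. An \emph{adjacency matrix} is a finite square matrix $A$ over $\bN$ with no zero rows. Its graph $G_A$ has $A_{vw}$ edges from $v$ to $w$, and may have sources. The algebra $\cO_A=C^*(G_A)$ is generated by orthogonal projections $S_v$ and elements $S_e$ with
\[
S_e^*S_f=\delta_{e,f}S_{r(e)},\qquad S_v=\sum_{s(e)=v}S_eS_e^* ,
\]
and $L_A$ is the $*$-algebra that they generate. Put
\[
F_k^r=\operatorname{span}\{S_\mu S_\nu^*: |\mu|=k+r,\ |\nu|=k\},\qquad F_k=F_k^0 .
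\]
These spaces increase with $k$. We have $F_k=\K(X(A)^{\otimes k})$, and $\F_A$ is the closure of $\bigcup_kF_k$.

For a square integer matrix $A$, let $D_A$ be the $\bZ[t^{\pm1}]$-module with generators $[v]$ and relations $[v]=t\sum_wA_{vw}[w]$. Integer row vectors $x,y$ represent the same element exactly when $xA^k=yA^k$ for some $k$. A matrix $R$ with $AR=RB$ induces $\widehat R:D_A\to D_B$ by $[v]\mapsto\sum_wR_{vw}[w]$. In particular $\widehat A=t^{-1}$.

For an adjacency matrix, we order $D_A$ by the cone generated by the $t^k[v]$. Then $D_A=K_0(\F_A)$ is the dimension triple, with $[S_\mu S_\mu^*]=t^{|\mu|}[r(\mu)]$. An \emph{isomorphism} $D_A\to D_B$ preserves the order unless we call it a module isomorphism. By Krieger's theorem \cite[\S7.5]{LM95}, one exists exactly when $A$ and $B$ are SE. Moreover, if $R\geq0$ and $\widehat R$ is an isomorphism, then $R$ is part of a shift equivalence $(R,S)$ of every large lag.

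An \emph{elementary equivalence} is a factorization $A=RS$, $B=SR$. In this case $\widehat R^{-1}=t\widehat S$. We call an isomorphism \emph{strong} if it is a composition of maps $\widehat R^{\pm1}$ coming from elementary equivalences over $\bN$ between adjacency matrices. Powers of $t$, deletion of sources, and conjugacies of shifts all give strong isomorphisms.

We will often use the following construction. If $ZR=RZ'$, then $R\oplus I$ intertwines
\begin{equation}\label{e:block}
A=\mat{Z&RK\\ J&W}\qquad\text{and}\qquad A'=\mat{Z'&K\\ JR&W}.
\end{equation}
If $(R,S)$ is an elementary equivalence from $Z$ to $Z'$, then
\begin{equation}\label{e:blockesse}
\left(\mat{R&0\\0&I},\ \mat{S&K\\ J&W}\right)
\end{equation}
is one from $A$ to $A'$. In particular, for adjacency matrices and nonnegative blocks, $\widehat{R\oplus I}$ is strong when $R$ is a power of $Z=Z'$.

\section{Polynomial isomorphisms}\label{s:poly}

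In this section we describe polynomial isomorphisms by finite unitary matrices, give a test for surjectivity, and extend polynomial isomorphisms from a subgraph to the whole graph.

\begin{Def}
A \emph{polynomial isomorphism} from $A$ to $B$ is a graded $*$-homomorphism $\varphi:L_A\to pM_k(L_B)p$ that extends to an isomorphism $\cO_A\to pM_k(\cO_B)p$, where $p\in M_k(L_B)$ is a full projection of $M_k(\F_B)$. An isomorphism $D_A\to D_B$ is \emph{polynomial} if it is induced by such a $\varphi$.
\end{Def}

Polynomial isomorphisms can be composed. We make no demand on $\varphi^{-1}$.

Let $R$ be a matrix over $\bN$ and let $U:X(A)\otimes X(R)\to X(R)\otimes X(B)$ be a unitary isomorphism. Let $p_R$ be the diagonal matrix with entries $S_{r(\rho)}$, indexed by the edges $\rho$ of $R$. As in \cite{MS19}, there is a unital graded $*$-homomorphism $\varphi_U$ from $L_A$ to the corner of $p_R$, given by
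\[
\varphi_U(S_e)_{\rho',\rho}=\sum_fU_{\rho'f,\,e\rho}\,S_f .
\]
Let $U_j:X(A)^{\otimes j}\otimes X(R)\to X(R)\otimes X(B)^{\otimes j}$ be the iterates of $U$. Then $\varphi_U(y)=U_j(y\otimes1)U_j^*$ for $y\in F_j$. We call $R$ \emph{forgetful} if $\varphi_U$ is a polynomial isomorphism for some $U$. The word comes from the theory of quantum memory channels \cite{KW05}, where condition \eqref{e:forget} and an analogue of Lemma \ref{l:test} appear. For automorphisms of Cuntz algebras that are polynomial in both directions, see \cite{CS11}.

\begin{Lemma}\label{l:forget}
The map $\varphi_U$ is a polynomial isomorphism if and only if $R$ has no zero rows, $\widehat R[1]$ is an order unit, and
\begin{equation}\label{e:forget}
\dist\big(U_j^*(x\otimes1)U_j,\ F_j\otimes1\big)\to0\qquad\text{for all }x\in\K(X(R)).
\end{equation}
\end{Lemma}

\begin{proof}
The first condition is injectivity, by the gauge-invariant uniqueness theorem. The second is fullness of $p_R$. The third says that $\K(X(R))$ lies in the closure of the range. This is equivalent to density. Indeed, $\K(X(R)\otimes X(B)^{\otimes j})$ is spanned by the spaces $\varphi_U(S_\mu)\K(X(R))\varphi_U(S_\nu)^*$ with $|\mu|=|\nu|=j$, and an element $y$ of degree one equals $\sum_e\varphi_U(S_e)\big(\varphi_U(S_e)^*y\big)$.
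\end{proof}

\begin{Lemma}\label{l:basic}
Strong isomorphisms are polynomial. Products of forgetful matrices are forgetful, and $B$ is forgetful from $B$ to $B$. If $h:D_A\to D_B$ is polynomial, then $t^{-a}h=\widehat R$ for some $a\geq0$ and some forgetful $R$.
\end{Lemma}

\begin{proof}
If $A=RS$ and $B=SR$, let $U$ be the identity of $X(R)\otimes X(S)\otimes X(R)$. Then $\K(X(R))\subseteq\varphi_U(F_1)$, so $\varphi_U$ maps $L_A$ onto the algebraic corner. Since $1_B$ is equivalent to a subprojection of a multiple of $p_R$ over some $F_j$, the inverse of $\varphi_U$ shows that $\widehat R^{-1}$ is polynomial too. The second assertion follows by composing the maps $\varphi_U$ and by taking $(R,S)=(B,I)$.

Let $\varphi$ induce $h$. Choose $a$ with $\varphi(S_e)\in M_k(F_a^1)$ for all $e$, and compose $\varphi$ with $x\mapsto(S_\mu^*xS_\nu)_{|\mu|=|\nu|=a}$, which induces $t^{-a}$. The vertices now go to orthogonal projections over $F_0$, which we diagonalize, and the edges go to matrices over $F_0^1$. The Cuntz--Krieger relations say that their coefficients form a unitary $U$.
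\end{proof}

\begin{Lemma}\label{l:test}
Let $\varphi$ be a unital endomorphism of $\cO_A$ with $\varphi(S_e)\in F_a^1$ for all $e$. If some linear map $\Psi:F_a\to\F_A$ satisfies $c:=\|\varphi\circ\Psi-\id_{F_a}\|_{cb}<1$, then $\varphi$ is surjective.
\end{Lemma}

\begin{proof}
Let $x\in F_{a+j}$. The elements $x_{\mu\nu}=\varphi(S_\mu)^*x\varphi(S_\nu)$, for $|\mu|=|\nu|=j$, lie in $F_a$ and form a matrix of norm at most $\|x\|$. Also $x=\sum\varphi(S_\mu)x_{\mu\nu}\varphi(S_\nu)^*$. Hence $\varphi\big(\sum S_\mu\Psi(x_{\mu\nu})S_\nu^*\big)$ is within $c\|x\|$ of $x$. By Riesz's lemma, the closed subspace $\varphi(\F_A)$ is all of $\F_A$. The generators are then in the range, as in Lemma \ref{l:forget}.
\end{proof}

\begin{Prop}\label{p:replace}
Let $Z,Z',A,A'$ be adjacency matrices as in \eqref{e:block}, with all blocks over $\bN$. If $R$ is forgetful, then so is $R\oplus I$.
\end{Prop}

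\begin{proof}
The order ideal generated by $\widehat{R\oplus I}[1]$ is $t$-invariant. It contains $[w]$ whenever $w$ indexes a nonzero column of $R\oplus I$. Write $Z'^b=SR$. Every path of length $b$ in $G_{A'}$ then meets such a vertex $w$, so the ideal is all of $D_{A'}$.

Let $U$ satisfy \eqref{e:forget}. Identify $X(RK)$ and $X(JR)$ with tensor products, and let $\widetilde U$ be $U$ in the upper left block and the identity in the other three. We have $\K(X(R\oplus I))=\K(X(R))\oplus\K(X(I))$, and the second summand is spanned by images of vertex projections.

So let $x\in\K(X(R))$ and put $x_i=U_i^*(x\otimes1)U_i$. The operator $\widetilde U_j^*(x\otimes1)\widetilde U_j$ vanishes on paths that start in the second block. On paths that leave the first block after $i<j$ steps, it acts as $x_i\otimes1$ on the initial factor $X(Z)^{\otimes i}\otimes X(R)\otimes X(K)$. This part lies in $F_j\otimes1$. On the remaining summand $X(Z)^{\otimes j}\otimes X(R)$ it acts as $x_j$. Hence $\widetilde U$ satisfies \eqref{e:forget}.
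\end{proof}

\section{Rotating a cycle}\label{s:cycle}

This section contains the main construction. Throughout, $A$ is primitive and $c_i:v_i\to v_{i+1}$, for $i\in\bZ/n$, is a cycle in $G_A$ with distinct vertices. We assume that each $v_i$ emits an edge other than $c_i$.

\begin{Thm}\label{t:rotate}
Suppose that the classes $[v_i]\in D_A$ are all equal. Then there is a gauge-equivariant automorphism $\beta$ of $\cO_A$ such that $\beta(L_A)\subseteq L_A$, $\beta$ induces the identity on $D_A$, and $\beta(S_{c_i})=S_{c_{i+1}}$ for all $i$.
\end{Thm}

We will join the cycle to its rotation by a path of partial isometries, follow the path approximately by a flow, and truncate the flow. The partial isometries describe finitely correlated states \cite{FNW92}. The plan is inspired by the connectedness of such states \cite{BO15} and by automorphic equivalence of gapped spin chains \cite{BMNS12}.

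Fix $N$ with $A^N>0$. Put $p_i=S_{v_i}$, $p=\sum p_i$, $\cP=\operatorname{span}\{p_i\}$ and $C=\sum S_{c_i}$. Let
\[
\mathcal X=\bigoplus_ip_iF_N^1p_{i+1},\qquad\V=\{T\in\mathcal X:T^*T=p\}.
\]
Call $T\in\V$ \emph{pure} if $\dist(T^{*m}xT^m,\cP)\to0$ for all $x\in F_N$. The element $C$ is pure, since $C^{*m}F_NC^m\subseteq\cP$ for $m\geq N$.

\begin{Lemma}\label{l:connected}
The pure elements form a connected open subset of $\V$.
\end{Lemma}

\begin{proof}
The manifold $\V$ is the product, over all $i$ and all vertices $w$, of the spaces of isometries from dimension $(A^N)_{v_{i+1}w}$ to dimension $(A^{N+1})_{v_iw}$. The second dimension is strictly larger, because $v_i$ emits a second edge. In particular $\V$ is a connected real analytic manifold, and it is Zariski dense in $\mathcal X$.

Let $\cH$ be the Hilbert space spanned by the paths of length $N$ that start on the cycle, so that $pF_Np\subseteq B(\cH)$. By separating the last edge, write $T\psi=\sum_e(T_e\psi)e$ with $T_e\in B(\cH)$. The map $\Phi(x)=\sum T_e^*xT_e$ is unital and completely positive. It maps $B(\cH)$ into $pF_Np$, where it agrees with $x\mapsto T^*xT$, and $\Phi(p_i)=p_{i+1}$. Thus $T$ is pure exactly when $\Phi$ has spectral radius less than one on $B(\cH)/\cP$. This is an open condition.

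We claim that $T\in\V$ fails to be pure exactly when the following holds.
\begin{itemize}
\item[$(*)$] There are a subspace $\cH'\neq0$ invariant under all $T_e$ and $p_i$, a scalar $\zeta\neq0$, and an invertible $y\in B(\cH')\setminus\cP|_{\cH'}$, with $yT_e=\zeta T_ey$ on $\cH'$ for all $e$.
\end{itemize}
Assume $(*)$, and let $q$ be the projection onto $\cH'$. Then $q\Phi^m(y^{\pm1})q=\zeta^{\pm m}y^{\pm1}$. Hence $|\zeta|=1$, and $\Phi^m(y)$ stays away from $\cP$.

Conversely, suppose $T$ is not pure. As $\Phi$ is power bounded, there is $x\notin\cP$ with $\Phi(x)=\zeta x$ and $|\zeta|=1$. Let $\omega$ be an invariant state with the largest possible support $q$. Invariance gives $(1-q)T_eq=0$. Conjugation by $\sum_je^{2\pi\sqrt{-1}j/n}p_j$ commutes with $\Phi$, so $q$ commutes with $\cP$. The sequence $\Phi^m(1-q)$ decreases to a fixed point that is killed by every invariant state, so it decreases to $0$. By the Schwarz inequality, $\Phi^m(z)\to0$ whenever $qzq=0$. It follows that $y=qxq$ is not in $q\cP$. On $\cH'=q\cH$ we have
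\[
\sum_e(yT_e-\zeta T_ey)^*(yT_e-\zeta T_ey)=q\Phi(y^*y)q-y^*y .
\]
Applying $\omega$ shows that both sides vanish. If $y^*y$ is scalar, we have $(*)$. If not, apply the same identity to $q+y^*y$, with $\zeta=1$. This element is not in $q\cP$, since only the scalars in $q\cP$ are fixed by $q\Phi(\cdot)q$. The claim follows.

By Chevalley's theorem, $(*)$ defines a constructible subset of the complex vector space $\mathcal X$. It misses a nonempty open subset of $\V$, so it is not Zariski dense. Hence there is a complex polynomial $f\neq0$ on $\mathcal X$ such that every $T\in\V$ with $f(T)\neq0$ is pure.

Let $\Omega$ be a component of $\V\cap\{f\neq0\}$, and let $T\in\Omega$. If we fix all columns of $T$ but one, the last column ranges over the unit sphere of a complex space of dimension at least two. A sphere contains no piece of a complex curve, so the zeros of $f$ have real codimension at least two in this sphere. The sphere therefore lies in $\overline\Omega$. By continuity the same holds for $T\in\overline\Omega$. Any two points of $\V$ are joined by a chain of such spheres, so $\overline\Omega=\V$. The pure elements form a set between $\Omega$ and $\overline\Omega$, which is therefore connected.
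\end{proof}

The formula $\sigma(x)=\sum_eS_exS_e^*$ defines an endomorphism of $\F_A\cap F_0'$, and $\sigma^j$ maps $F_k\cap F_0'$ isometrically onto $F_{k+j}\cap F_j'$. Moreover
\begin{equation}\label{e:commute}
y\,\sigma^j(x)=\sigma^{j+r}(x)\,y\qquad(y\in F_a^r,\ j\geq a).
\end{equation}
An \emph{interaction of range $k$} is a skew-adjoint $H\in F_k\cap F_0'$. It defines a $*$-derivation of $L_A$ by $\delta_H(S_v)=0$ and $\delta_H(S_e)=HS_e$. With $H_{[b]}=\sum_{0\leq j<b}\sigma^j(H)$, we have
\begin{equation}\label{e:delta}
\delta_H(y)=H_{[b+r]}\,y-y\,H_{[b]}\qquad(y\in F_a^r,\ b\geq a).
\end{equation}
In the next two lemmas $T$ ranges over a fixed compact set of pure elements, and the constants depend only on that set.

\begin{Lemma}\label{l:recover}
There are constants $m$ and $\kappa$ with the following property. For every $k\geq N$ and every skew-adjoint $K\in pF_kp$ commuting with $\cP$, there is an interaction $H$ of range $k+m$ with
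\[
\|H\|\leq\kappa\|K\|,\qquad\|\sigma^N(H)T^m-T^mK\|\leq\tfrac1{16}\|K\|.
\]
\end{Lemma}

\begin{proof}
Assume $\|K\|=1$. Let $\Gamma$ be a finite group of unitaries that spans $F_N$. Put $V=T^m$ and
\[
G=\sum_{u\in\Gamma}uVV^*u^*,\qquad Y=\sum_{u\in\Gamma}uVKV^*u^* .
\]
Both lie in $F_{k+m}\cap F_N'$. As $m\to\infty$, the elements $V^*uV$ approach $\cP$ uniformly in $T$. Since $K$ commutes with $\cP$, we get $\|[G,Y]\|\to0$ and $\|YV-GVK\|\to0$, uniformly in $T$, $k$ and $K$.

Let $\varepsilon=32^{-2}$ and $g=(G+\varepsilon)^{-1}$. From $VV^*\leq G$ we get
\[
\|(1-gG)V\|^2\leq\varepsilon^2\|gGg\|\leq\varepsilon.
\]
So $X=\frac12(gY+Yg)$ satisfies $\|XV-VK\|\leq\frac1{16}$ once $m$ is large. It is skew-adjoint, has norm at most $|\Gamma|/\varepsilon$, and lies in $F_{k+m}\cap F_N'$. Write $X=\sigma^N(H)$.
\end{proof}

Call $\xi\in F_k^1$ \emph{tangent} at $T$ if $\xi=\sum p_i\xi p_{i+1}$ and $T^*\xi+\xi^*T=0$. Every $\delta_H(T)$ is tangent.

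\begin{Lemma}\label{l:linear}
There are constants $\kappa,c>0$ such that, for every tangent $\xi\in F_N^1$ and every large $\ell$, some interaction $H$ of range $\ell$ satisfies
\[
\|H\|\leq\kappa\|\xi\|,\qquad\|\xi-\delta_H(T)\|\leq e^{-c\ell}\|\xi\|.
\]
\end{Lemma}

\begin{proof}
Let $\xi\in F_k^1$ be tangent of norm one, with $k\geq N$ arbitrary. It suffices to find $H$ with $\|\xi-\delta_H(T)\|\leq\frac12$, with bounded norm, and with range at most $k$ plus a constant. We can then iterate on the remainder.

For a tangent $\eta$ put
\[
K_\eta=\eta T^*-T\eta^*(1-TT^*),\qquad\eta_r=\sum_{0\leq j<r}T^j\eta T^{r-1-j}.
\]
Then $K_\eta$ is skew-adjoint, commutes with $\cP$, has norm at most $2\|\eta\|$, and satisfies $K_\eta T=\eta$.

Apply Lemma \ref{l:recover} to $K_\xi$ to get $H'$, and let $\eta=\xi-\delta_{H'}(T)$. By \eqref{e:delta},
\[
\eta_r=\sum_{0\leq j<r}T^jK_\xi T^{r-j}-H'_{[N+r]}T^r+T^rH'_{[N]}.
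\]
For $m\leq j<r$, the $j$th summand is within $\frac18$ of $\sigma^{N+j-m}(H')T^r$, by \eqref{e:commute}. Only a bounded number of terms remain. Hence there is a constant $\kappa_1$ with
\[
\|\eta_r\|\leq r/8+\kappa_1,\qquad\|K_\eta\|\leq\kappa_1 .
\]

We remove most of $\eta$ by an inner derivation, in the manner of Berg \cite{Ber74}. Let $\Sigma_j=\sum_{0\leq i<j}T^iK_\eta T^{*i}$, so that $[\Sigma_j,T]=\eta-T^jK_\eta T^{*j}T$. The average $\Sigma=r^{-2}\sum_{0\leq j<r^2}\Sigma_j$ satisfies
\[
[\Sigma,T]=\eta-r^{-2}\,\Sigma_{r^2}T .
\]
Put $V=T^r$ and $q=p-VV^*$. Since $\Sigma_r$ is skew-adjoint and $\Sigma_rV=\eta_r$, we have $\|\Sigma_r-q\Sigma_rq\|\leq2\|\eta_r\|$. Also $\Sigma_{r^2}=\sum_{0\leq a<r}V^a\Sigma_rV^{*a}$, and the projections $V^aqV^{*a}$ are orthogonal. Therefore
\[
r^{-2}\|\Sigma_{r^2}\|\leq r^{-2}\big(r\kappa_1+2r\|\eta_r\|\big)\leq\tfrac14+3\kappa_1/r .
\]
Fix $r\geq12\kappa_1$. The element $\Sigma$ commutes with $F_0$, so $[\Sigma,\cdot\,]=\delta_{\Sigma-\sigma(\Sigma)}$. Take $H=H'+\Sigma-\sigma(\Sigma)$.
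\end{proof}

A unitary $u\in F_k\cap F_0'$ defines an injective endomorphism $\lambda_u$ of $\cO_A$ that fixes each $S_v$ and sends $S_e$ to $uS_e$.

\begin{Prop}\label{p:move}
For every pure $T$ there is a unitary $u$ in some $F_k\cap F_0'$ such that $\lambda_u$ is an automorphism and $\lambda_u(C)=T$.
\end{Prop}

\begin{proof}
Choose a smooth path $(T_s)_{0\leq s\leq1}$ of pure elements from $C$ to $T$. Let $\ell$ be large, and write $\approx$ for equality up to an error that is exponentially small in $\ell$. By Lemma \ref{l:linear} and compactness, there is a piecewise constant family of interactions $H(s)$ of range $\ell$ with $\dot T_s\approx\delta_{H(s)}(T_s)$. Their norms are at most a constant $\kappa$ independent of $\ell$.

Let $W_b(s)\in F_{b+\ell}\cap F_0'$ be the unitary solution of $\dot W_b=H(s)_{[b]}W_b$ with $W_b(0)=1$, and write $W_b$ for $W_b(1)$. By \eqref{e:delta}, the derivative of $W_{b+1}(s)^*T_sW_b(s)$ is $\approx0$ for $b\geq N$. Thus
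\begin{equation}\label{e:transport}
W_{b+1}CW_b^*\approx T .
\end{equation}

We need a Lieb--Robinson estimate \cite{LR72}. Let $x$ be a contractive matrix over $F_a^r$, and let $x_b(s)=W_{b+r}(s)xW_b(s)^*$. We claim that
\begin{equation}\label{e:LR}
x_{b'}(1)\approx x_b(1)\qquad\text{uniformly for }b'\geq b\geq a+\ell^3 .
\end{equation}
Let $b\geq a+\ell$ and $b\leq b'\leq b+\ell$. The difference $y=x_{b'}-x_b$ satisfies
\[
\dot y=H_{[b'+r]}y-yH_{[b']}+\sum_{b\leq j<b'}\big(\sigma^{j+r}(H)x_b-x_b\sigma^j(H)\big).
\]
The first two terms generate an isometric flow. By \eqref{e:commute}, the sum vanishes when $x_b$ is replaced by $x_{b-\ell}$, which has entries in $F_b^r$. So $f_b(s)=\max_{b\leq b'\leq b+\ell}\|x_{b'}(s)-x_b(s)\|$ satisfies $f_b(s)\leq2\kappa\ell\int_0^sf_{b-\ell}$. Hence $f_b(1)\leq2(2\kappa\ell)^j/j!$ for $b\geq a+j\ell$. Summing over $j\geq\ell^2$ proves \eqref{e:LR}. Using $-H(1-s)$ in place of $H(s)$ gives the same estimate for the unitaries $W_b^*$.

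Now fix $b=\ell^3$ and $a=b+\ell+1$. Put $u_j=W_{j+1}\sigma(W_j)^*$, so that $u_jS_e=W_{j+1}S_eW_j^*$. By \eqref{e:LR}, $u_j\approx u_b$ for all $j\geq b$. By \eqref{e:transport}, $T'=u_bC\approx T$. Let $z$ be the unitary in the polar decomposition of
\[
TT'^*+(1-TT^*)(1-T'T'^*).
\]
Then $z\in F_a\cap F_0'$, $z\approx1$ and $zT'=T$. So $u=zu_b\in F_a\cap F_0'$ satisfies $\lambda_u(C)=uC=T$.

It remains to prove surjectivity. Let $d=a+\ell^3+\ell$. On $F_d$, the map $\lambda_u$ is conjugation by
\[
u\,\sigma(u)\cdots\sigma^{d-1}(u)\approx u_{b+d-1}\,\sigma(u_{b+d-2})\cdots\sigma^{d-1}(u_b)=W_{b+d}\,\sigma^d(W_b)^* .
\]
Here we used that $d$ is polynomial in $\ell$. The last factor commutes with $F_d$, so $\lambda_u\approx\Ad W_{b+d}$ on $F_d$ in the completely bounded norm. The map $\Psi=\Ad W_{d-\ell}^*$ sends $F_a$ into $F_d$, and $\Psi\approx\Ad W_{b+d}^*$ on $F_a$ in the same norm, by \eqref{e:LR}. Hence Lemma \ref{l:test} applies for large $\ell$.
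\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rotate}]
Since the classes $[p_i]$ agree, for large $N$ there is a unitary $w\in F_N$ with $wp_{i+1}w^*=p_i$ for all $i$. Then $T=wCw^*$ lies in $\V$ and is pure. Take $u$ from Proposition \ref{p:move} and put $\beta=\Ad w^*\circ\lambda_u$. This map fixes the class of every vertex. It also fixes $C$ and sends $p_i$ to $p_{i+1}$, so it sends $S_{c_i}=p_iC$ to $S_{c_{i+1}}$.
\end{proof}

\section{Sign-gyration numbers}\label{s:sgc}

In this section we show that polynomial isomorphisms can have arbitrary sign-gyration numbers, and we deduce the primitive case of Theorem \ref{t:lift}.

Order the periodic orbits of an edge shift lexicographically, and mark the least point of each. For a conjugacy, let $OS_m\in\bZ/2$ be the sign of the induced bijection between orbits of length $m$. Let $GY_m\in\bZ/m$ be the total displacement of their marked points. The \emph{sign-gyration number} of the conjugacy is
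\[
GY_m+\frac m2\sum_{i\geq1,\ 2^i\mid m}OS_{m/2^i}\ \in\bZ/m .
\]
We use the following facts from \cite{KRW92,Wag90}; see also \cite{KR99}.
\begin{enumerate}
\item For the conjugacy given by an elementary equivalence $(R,S)$ over $\bN$, this number is the reduction of an integer-valued polynomial in the entries of $R$ and $S$. The polynomial defines $\sgc_m(R,S)$ for all integer matrices $R,S$.
\item Every module isomorphism $h:D_A\to D_B$ is induced by a chain of elementary equivalences over $\bZ$ and their inverses. The signed sum of $\sgc_m$ along the chain depends only on $h$.
\end{enumerate}
We call this sum $\sgc_m(h)$. It is additive under composition.

In \cite{Dec}, the sign-gyration numbers of $h$ up to a fixed period are collected into an obstruction with values in a finite group, and $h$ is realized by a conjugacy when the obstruction vanishes. We use this result in the following form.

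\begin{Thm}[\cite{Dec}]\label{t:realization}
For every primitive $B$ there is an integer $N$ with the following property. If $A$ is primitive and $h:D_A\to D_B$ is an isomorphism with $\sgc_m(h)=0$ for all $m\leq N$, then $h$ is strong.
\end{Thm}

Say that $R$ is a \emph{chain product} if $R=R_1\cdots R_k$ for consecutive elementary equivalences $(R_i,S_i)$ over $\bZ$. If $\widehat R:D_Z\to D_{Z'}$ is a module isomorphism, then $RZ'^a$ is a chain product for large $a$. To see this, take a chain inducing $\widehat R$, replace each backward step $(R_i,S_i)$ by the forward step $(S_i,R_i)$, and append copies of $(Z',I)$. Below, $|K|$ denotes the entrywise absolute value.

\begin{Lemma}\label{l:local}
Consider \eqref{e:block} with integer blocks. Suppose that $R$ is a chain product and that $|K||W|^j|J|=0$ for $0\leq j<m$. Then $\sgc_m(\widehat{R\oplus I})=\sgc_m(\widehat R)$.
\end{Lemma}

\begin{proof}
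At the $i$th step of the chain use \eqref{e:blockesse}, with $R_{i+1}\cdots R_kK$ and $JR_1\cdots R_{i-1}$ in place of $K$ and $J$. The hypothesis persists, so it suffices to treat one step. An integer-valued polynomial is periodic modulo $m$. We may therefore replace the negative entries by positive ones without changing either side. Now no closed path of length at most $m$ meets both blocks. The conjugacy acts as that of $(R,S)$ on the orbits in the first block, and as the identity on those in the second.
\end{proof}

\begin{Prop}\label{p:model}
Fix $n\geq2$. For every large multiple $\ell$ of $n$ there are an essential matrix $Z$ and a polynomial automorphism $g$ of $D_Z$ such that:
\begin{enumerate}
\item $G_Z$ has $(n+1)\ell$ vertices and no cycle of length less than $\ell$;
\item the spectral radius of $Z$ tends to $1$ as $\ell\to\infty$;
\item $\sgc_n(g)=\pm1$, and $\sgc_m(g)=0$ for all other $m<\ell$.
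\end{enumerate}
\end{Prop}

\begin{proof}
Let $G_Q$ have vertices $v_i$ and $x_{i,k}$, for $i\in\bZ/n$ and $1\leq k\leq\ell$, and the following edges:
\begin{itemize}
\item the cycle $c_i:v_i\to v_{i+1}$;
\item the cycles $x_{i,\ell}\to x_{i,\ell-1}\to\dots\to x_{i,1}\to x_{i,\ell}$;
\item the \emph{entrances} $a_i:x_{i,1}\to v_i$;
\item the \emph{exits} $v_i\to x_{i+1,\ell}$, and $v_i\to x_{j,\ell-1}$ for $j\neq i$.
\end{itemize}
This graph is strongly connected and has cycles of the coprime lengths $n$ and $\ell+n-1$, so $Q$ is primitive. The cycle $(c_i)$ gives its only periodic orbit of length less than $\ell$.

Put $y_i=[v_i]+[x_{i,\ell}]$. Then $[x_{i,k}]=t^ky_i$ and $[v_i]=(1-t^\ell)y_i$. The relation at $v_i$ reads $y_i=ty_{i+1}+t^\ell\sum_jy_j$. So the differences $d_i=y_i-y_{i+1}$ satisfy $d_i=td_{i+1}$, and hence $d_i=t^\ell d_i$. It follows that all $[v_i]$ are equal. Let $\beta$ be given by Theorem \ref{t:rotate}, and let $\theta$ be induced by the graph automorphism $i\mapsto i+1$. Then $\alpha=\theta^{-1}\beta$ fixes every $S_{c_i}$. It acts on $D_Q$ as $\widehat\Theta$, where $\Theta$ is the permutation matrix of $\theta^{-1}$.

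We now remove the short cycle by Boyle's covering construction \cite{Boy83}. Replace it by a cycle with vertices $w_j$, for $j\in\bZ/\ell$, where $w_j$ lies over $v_{j\bmod n}$. Replace $a_i$ by one edge to each $w_j$ over $v_i$. Let the exits from $v_i$ start at $w_i$, for $0\leq i<n$. Call the new graph $G_Z$. Then (1) is clear. A path of length $\ell$ uses at most two exits and at most two entrances. So the number of such paths is polynomially bounded in $\ell$, which gives (2).

Sending each generator to the sum of its lifts embeds $\cO_Q$ in $\cO_Z$. The algebra $\cO_Z$ is generated by $\cO_Q$ and the projections $S_{w_j}$. Define $\gamma$ on the generators of $\cO_Z$ as follows. It fixes the vertices and edges of the new cycle, sends the entrance $S_{a_i}S_{w_j}$ to $\alpha(S_{a_i})S_{w_j}$, and agrees with $\alpha$ on the other generators. The Cuntz--Krieger relations are preserved, because $\alpha$ fixes both $S_{v_i}$ and the total range $S_{v_i}-S_{c_i}S_{c_i}^*$ of its exits. Thus $\gamma$ is an endomorphism that extends $\alpha$ and maps $L_Z$ into itself. It is injective by the gauge-invariant uniqueness theorem. Its range contains $\cO_Q$ and all $S_{w_j}$, so it is an automorphism. Let $g=\gamma_*$.

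To prove (3), use the basis consisting of the vertices of $G_Q$ and the $w_j$ with $n\leq j<\ell$. In this basis $Z$ becomes an integer matrix $\left[\begin{smallmatrix}Q&0\\ J&W\end{smallmatrix}\right]$. The map $g$ acts by $\Theta$ on the first group of generators and fixes the second. Applying $g$ to the relations of the second group gives $J\Theta Q^a=JQ^a$ for some $a$. Hence $Q^a\oplus I$ and $\Theta Q^a\oplus I$ have the same target in \eqref{e:block}, and the maps that they induce differ by $g$. By Lemma \ref{l:local} with $K=0$,
\[
\sgc_m(g)=\sgc_m(\widehat{\Theta Q^a})-\sgc_m(\widehat{Q^a})=\sgc_m(\widehat\Theta).
\]
Finally, $\widehat\Theta$ is induced by a graph automorphism that moves the only short orbit by one step.
\end{proof}

\begin{Thm}\label{t:prescribe}
Let $A\neq[1]$ be primitive, and let $\epsilon_m\in\bZ/m$ for $2\leq m\leq N$. Then there are a primitive $A'$ and a polynomial isomorphism $f:D_A\to D_{A'}$ with $\sgc_m(f)=\epsilon_m$ for $2\leq m\leq N$.
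\end{Thm}

\begin{proof}
Let $\ell$ be a large multiple of $N!$. Take $(Z_n,g_n)$ from Proposition \ref{p:model} for $2\leq n\leq N$, and put $Z=\bigoplus Z_n$. By Lemma \ref{l:basic} there are forgetful chain products $R_n$ with $\widehat R_n=t^{-a}g_n$. The factor $t^{-a}$ does not affect $\sgc_m$ for $m\leq N$, because $Z_n$ has no short cycles. Consider the finitely many matrices
\[
R=\bigoplus_nR_n^{k_n},\qquad0\leq k_n<n .
\]
They are forgetful chain products. By Lemma \ref{l:local}, they realize every value of $(\sgc_m(\widehat R))_{2\leq m\leq N}$. Fix $b>N$ such that each of them satisfies $RS=Z^b$ for some $S$ over $\bN$.

Let $\lambda>1$ be the spectral radius of $A$. For large $\ell$, the shift of $Z$ has entropy at most $\frac12\log\lambda$. It has no points of period $m<\ell$, and at most $N(N+1)m\lambda^{m/2}$ points of period $m\geq\ell$. The shift of $A$ has at least $\lambda^m/2$ points of least period $m\geq\ell$. By Krieger's embedding theorem and Nasu's masking lemma \cite[\S\S10.1--10.2]{LM95}, $A$ is SSE to a matrix whose graph contains $G_Z$.

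Write this matrix as $P^TZP+Y$, where $Y\geq0$ and $P$ is the inclusion matrix of the vertices of $G_Z$. Exchanging the factors in $\mat{P^T&Y}\left[\begin{smallmatrix}ZP\\ I\end{smallmatrix}\right]$ makes $Z$ the upper left block. Next use the elementary equivalence
\[
\mat{Z&K\\ J&W}=\mat{I&K&0\\0&0&I}\mat{Z&0\\0&I\\ J&W}\ \longrightarrow\ \mat{Z&ZK&0\\0&0&I\\ J&JK&W}.
\]
It multiplies the upper right block by $Z$. It also lengthens by one the shortest excursion from the first block. After $b$ such steps and deletion of sources, we have a strong isomorphism $f_0$ from $D_A$ to the module of an essential matrix
\[
\mat{Z&Z^bK_0\\ J&W},\qquad K_0W^jJ=0\ \text{ for }0\leq j<N .
\]

Now choose $R$ with $\sgc_m(\widehat R)=\epsilon_m-\sgc_m(f_0)$ for $2\leq m\leq N$. Put $K=SK_0$, and let $A'$ be as in \eqref{e:block}. The isomorphism $f=\widehat{R\oplus I}\circ f_0$ is polynomial by Proposition \ref{p:replace}, and it has the required numbers by Lemma \ref{l:local}. The matrix $A'$ is essential and SE to $A$, so it is primitive.
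\end{proof}

\begin{Cor}\label{c:primitive}
If $A$ and $B$ are primitive, then every isomorphism $h:D_A\to D_B$ is polynomial.
\end{Cor}

\begin{proof}
The case $A=B=[1]$ is trivial. Otherwise take $N$ from Theorem \ref{t:realization}, and take $f$ from Theorem \ref{t:prescribe} with $\epsilon_m=\sgc_m(h)$. Then $hf^{-1}$ is strong, so $h=(hf^{-1})f$ is polynomial.
\end{proof}

\section{Shift equivalence and polynomial isomorphisms}\label{s:final}

We now pass to arbitrary adjacency matrices and prove the results of the introduction. The irreducible components are joined by Proposition \ref{p:replace} and Riesz interpolation.

\begin{proof}[Proof of Theorem \ref{t:lift}]
We show that $h$ is polynomial by induction on the number of $t$-invariant order ideals of $D_A$. These ideals correspond to the saturated hereditary sets of vertices, so there are finitely many.

Suppose first that there is no nontrivial one. After deleting sources, $A$ and $B$ are irreducible. If $A$ has period $d$, it is SSE to the block cyclic matrix with $d$ blocks $I,\dots,I,A_0$, where $A_0$ is primitive. The minimal order ideals of $D_A$ are the $d$ translates of $D_{A_0}$. So $B$ has the same form, and for some $j$ the map $t^jh$ restricts to an isomorphism $D_{A_0}\to D_{B_0}$. By Corollary \ref{c:primitive} and Lemma \ref{l:basic}, we may choose $j$ so that this restriction comes from a forgetful $R_0$, with unitary $U_0$. On $R=R_0\oplus\dots\oplus R_0$, use $U_0$ in the last block and the identity in the others. This unitary satisfies \eqref{e:forget}, and $\widehat R=t^jh$.

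Now let $\mathcal I$ be a nontrivial invariant order ideal of $D=D_A$, and identify $D_B$ with $D$ through $h$. Listing last the vertices whose classes lie in $\mathcal I$, we get
\[
A=\mat{A_1&X\\0&A_2},\qquad B=\mat{B_1&Y\\0&B_2}.
\]
Here $D_{A_1}\cong D/\mathcal I\cong D_{B_1}$ and $D_{A_2}\cong\mathcal I\cong D_{B_2}$. By induction, these two isomorphisms $h_1$ and $h_2$ are polynomial. Let $\mathbf v,\mathbf v_2$ be the columns of vertex classes in the two blocks of $A$, and let $\mathbf w,\mathbf w_2$ be those of $B$.

\emph{Step 1: we may assume that $A_1=B_1$ and $\mathbf v\equiv\mathbf w$ modulo $\mathcal I$.}
Write $t^{-a}h_1=\widehat R$, with $R$ forgetful and $RS=A_1^b$. By \eqref{e:blockesse}, a strong isomorphism replaces $X$ by $A_1^bX=R(SX)$. Proposition \ref{p:replace} then replaces $A_1$ by $B_1$. The composite induces $h_1$ on the quotient up to a power of $t$, and powers of $t$ are strong.

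From now on put $\tau=tA_1$, acting on columns over $D$. Then
\[
\mathbf v-\tau\mathbf v=tX\mathbf v_2\geq0,\qquad\mathbf w-\tau\mathbf w=tY\mathbf w_2\geq0 .
\]

\emph{Step 2: if $\mathbf v=\mathbf w$, then $h$ is polynomial.}
Write $t^{-a}h_2=\widehat R$ with $R$ forgetful. From $X\mathbf v_2=Y\mathbf w_2$ we get $XR\mathbf w_2=YB_2^a\mathbf w_2$. After multiplying $R$ by a power of $B_2$ and increasing $a$ accordingly, we have $XR=YB_2^a$. So $I\oplus R$ and $I\oplus B_2^a$ intertwine $A$ and $B$, respectively, with the same matrix. The first is forgetful by Proposition \ref{p:replace}, and the second induces a strong isomorphism. Finally,
\[
h=(\widehat{I\oplus B_2^a})^{-1}\circ\widehat{I\oplus R}.
\]

\emph{Step 3: if $\tau\mathbf v\leq\mathbf v'\leq\mathbf v$, then a strong isomorphism replaces $\mathbf v$ by $\mathbf v'$ and keeps $A_1$.}
The columns $\mathbf v-\mathbf v'$ and $\mathbf v'-\tau\mathbf v$ are positive, and their sum is $tX\mathbf v_2$. Applying $I\oplus A_2^a$ replaces $X$ by $XA_2^a$ and $\mathbf v_2$ by $t^a\mathbf v_2$, and it keeps $\mathbf v$. By taking $a$ large, we may assume that $X=G+G'$, with $G,G'$ over $\bN$ and $\mathbf v-\mathbf v'=tG\mathbf v_2$. Now use
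\[
A=\mat{I&G&0\\0&0&I}\mat{A_1&G'\\0&I\\0&A_2}\ \longrightarrow\ \mat{A_1&A_1G&G'\\0&0&I\\0&0&A_2}.
\]
The three new blocks have classes $\mathbf v'$, $t\mathbf v_2$ and $\mathbf v_2$.

\emph{Step 4: the moves of Step 3 lead from $\mathbf v$ and from $\mathbf w$ to a common column.}
For large $k$ we have $\mathbf w=t^k(P_1\mathbf v+P_2\mathbf v_2)$, with $P_1,P_2$ over $\bN$. Since $\mathbf w\equiv\mathbf v$ modulo $\mathcal I$, increasing $k$ makes $P_1=A_1^k$. Hence $\tau^k\mathbf v\leq\mathbf w$ for large $k$, and by symmetry $\tau^k\mathbf w\leq\mathbf v$.

Pass to the direct limit of the group of columns under $\tau$. This is a group with Riesz interpolation, on which $\tau$ is an order automorphism. The element $\mathbf z_{2k}=\tau^k\mathbf w$ satisfies, with $i=2k$,
\begin{equation}\label{e:interp}
\tau^i\mathbf v\leq\mathbf z_i\leq\mathbf v,\qquad\tau\mathbf z_i\leq\mathbf z_i .
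\end{equation}
Given $\mathbf z_i$ satisfying \eqref{e:interp} with $i\geq1$, interpolate to find $\mathbf z_{i-1}$ with
\[
\mathbf z_i,\ \tau^{i-1}\mathbf v\ \leq\ \mathbf z_{i-1}\ \leq\ \mathbf v,\ \tau^{-1}\mathbf z_i .
\]
Then $\tau\mathbf z_{i-1}\leq\mathbf z_i\leq\mathbf z_{i-1}$, and \eqref{e:interp} holds for $i-1$. The process ends with $\mathbf z_0=\mathbf v$. After applying a large power $\tau^b$, these finitely many elements and inequalities lift to columns over $D$. So the moves lead from $\tau^b\mathbf v$ to $\tau^{b+k}\mathbf w$. Applying $\tau$ is itself a move, so they also lead from $\mathbf v$ to $\tau^b\mathbf v$ and from $\mathbf w$ to $\tau^{b+k}\mathbf w$.

The moves change $A_2$ and $B_2$, but not $\mathcal I$. Hence Step 2 applies, and the induction is complete. If $h[1]=[1]$, then $p$ is equivalent to $1$ by a partial isometry over some $F_j$. Conjugating by it gives the last assertion.
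\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Assume (1). Krieger's theorem, Theorem \ref{t:lift} and Lemma \ref{l:basic} give $R$ and $U$ such that $\varphi_U$ is a polynomial isomorphism. In degree zero, this says that $M=X(R)\otimes\F_B$ is an imprimitivity bimodule. The Pimsner dilations are the degree one parts of $\cO_A$ and $\cO_B$. So in degree one we get $X(A)_\infty\otimes M\cong M\otimes X(B)_\infty$, which is (2).

If (2) holds, then $\varphi_U$ satisfies the conditions of Lemma \ref{l:forget}, which gives (3). If (3) holds, the gauge-invariant uniqueness theorem gives an equivariant isomorphism $\cO_A\cong pM_k(\cO_B)p$. Brown's stabilization theorem, applied to the full projection $p\in M_k(\F_B)$, then gives (4). Finally, (4) implies (1) by Krieger's corollary \cite[Section 7]{CDE}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cutoff}]
By \cite{BD26}, there are primitive $A$ and $B$ with an isomorphism $h:D_A\to D_B$ preserving $[1]$, such that $L_A$ and $L_B$ are not graded isomorphic. Apply Theorem \ref{t:lift} to $h$ and to $h^{-1}$.
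\end{proof}

\begin{Rmk}
Suppose that the unitary $U$ in Theorem \ref{t:main} comes from a path isomorphism. For a matrix unit $x$, the operator in \eqref{e:forget} has entries $0$ and $1$. It therefore lies in $F_j\otimes1$ as soon as the distance is less than $\frac12$. Then $\varphi_U$ maps $L_A$ onto the algebraic corner, and $A$ and $B$ are SSE by \cite{BD26}. So condition (2) describes SE when $U$ may be any unitary, and SSE when $U$ must be a permutation matrix.
\end{Rmk}

\end{document}
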